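\documentclass[runningheads,11pt]{llncs}
\usepackage{amsmath,amssymb}

\def\bR{{\mathbb R}}
\def\cD{{\mathcal D}}
\def\cE{{\mathcal E}}
\def\cN{{\mathcal N}}
\def\cT{{\mathcal T}}
\def\cW{{\mathcal W}}
\def\fe{{\mathfrak e}}
\def\re{{\mathrm e}}
\def\eps{\varepsilon}
\def\Re{\operatorname{Re}}
\def\Tr{\operatorname{Tr}}

\begin{document}

\title{Distorted Brownian motions and planar Fermi gases with point interactions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\titlerunning{Planar Fermi gases with point interactions}
\institute{}
\maketitle

\begin{abstract}
We consider finitely many species of fermions in the plane, with arbitrary masses, where particles of different species attract each other through point interactions. We prove that the energy is bounded below by a negative constant times the number of particles outside the largest species. In particular, the planar Fermi polaron is stable for every mass ratio. We also determine the ground state energy at high density, including the first correction to the ideal gas. Both lower bounds come from an $h$-transform that turns each particle into a distorted Brownian motion in the frozen field of the others.
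\end{abstract}

\section{Introduction}

A \emph{distorted Brownian motion} is the diffusion associated with an energy form $\int|\nabla u|^2F^2dx$. Such forms have been used to describe point interactions since \cite{AHS}. Li and Lou \cite{LL}, building on \cite{FL}, take $F$ to be a multiple of $\re^{-\gamma|x|}/|x|$ on $\bR^3$. The $h$-transform by this function converts a point interaction into a diffusion that reaches the centre, and they use this diffusion as a building block for Brownian motion on a space with varying dimension. They suggest planar and multi-centre densities as further building blocks, but do not consider systems of many particles. Here we use building blocks of that kind to settle the stability problem for planar Fermi gases.

The model has $q\ge2$ species of fermions in $\bR^2$. Species $s$ consists of $N_s$ particles of mass $m_s$, and we put $N:=\sum_sN_s$ and $c_s:=1/(2m_s)$. The particles move freely, except that when particles $i,j$ of species $s\ne t$ meet, the wave function behaves like a multiple of $\ln(a_{st}/|x_i-x_j|)$. The number $a_{st}>0$ is the scattering length. Such a pair has one bound state, with binding energy
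\[
B_{st}=4\re^{-2\gamma_{\rm E}}(c_s+c_t)\,a_{st}^{-2},
\]
where $\gamma_{\rm E}$ is Euler's constant. For $q=2$ this is the standard model of the planar BCS--BEC crossover, and for $q=2$, $N_2=1$ it is the \emph{Fermi polaron}; see \cite{LP}.

Dell'Antonio, Figari and Teta \cite{DFT} constructed the Hamiltonian, and Griesemer and Hofacker \cite{GH} obtained it, for arbitrary masses, as a limit of short-range potentials. These works bound it from below for each $N$, but the bounds deteriorate very quickly as $N$ grows. Without the Pauli principle this cannot be avoided: Frank and Seiringer \cite{FS26} recently proved that the bosonic energy behaves like $-\re^{CN}$ (see also \cite{LW}). For fermions one expects a lower bound linear in $N$, which is needed for a thermodynamic limit. The closest result known to us is due to Griesemer and Linden \cite{GL}. They bound the energy of the polaron uniformly in $N_1$, provided that $m_2>1.225\,m_1$. This leaves lighter impurities open, as well as gases with many particles of several species. A three-dimensional polaron bound, also under a condition on the masses, is in \cite{MS}.

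Our first result, Theorem~\ref{T1}, removes these restrictions. Put $M:=\max_{s,t}m_s/m_t$ and $B:=\max_{s\neq t}B_{st}$. Then the Hamiltonian satisfies
\begin{equation}\label{I1}
H\ \ge\ -\re^{C\sqrt M}\,B\,(N-N_1),
\end{equation}
where $C$ depends only on $q$. The order $\sqrt M$ in the exponent is optimal, already for the polaron.

Our second result, Theorem~\ref{T2}, concerns the gas in a large square, with densities $\rho_s$ and total density $\rho$. Put $a:=\min_{s\ne t}a_{st}$ and $L:=\ln(\rho a^2)$. For large $L$, the ground state energy per unit area is
\begin{equation}\label{I2}
\sum_s2\pi c_s\rho_s^2-\frac{4\pi}{L}\sum_{s<t}(c_s+c_t)\rho_s\rho_t+O\big(\rho^2L^{-4/3}\big).
\end{equation}
The first two terms are those predicted in the physics literature \cite{Bl,LP}. Lieb, Seiringer and Solovej \cite{LSS} proved the corresponding formula for repulsive potentials at low density. In the attractive case one must also rule out collapse, and we know of no earlier proof even of the leading term.

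The method is as follows. Point interactions are boundary conditions, so the energy is exactly the sum of the energies of the individual particles, each moving among the frozen particles of the other species. We apply an $h$-transform to each summand separately. The function $h=F$ is $1$ plus a sum of truncated Green functions, one for each frozen particle. The result is the energy of a distorted Brownian motion minus a soft potential with a small coupling $g$. The truncation radii must shrink where frozen particles crowd together, and there the potential becomes large. We show that the Pauli principle, applied to the distorted forms, pays for this.

Several ingredients come from earlier work. Trading a singular interaction for a soft one is the idea of Dyson's lemma \cite{Dy,LYn}, and \cite{LSS} applies it to fermions with the other species frozen. Bounds on nearest-neighbour distances by the kinetic energy go back to \cite{DL,LYa}, and our subdivision into squares is modelled on \cite{LS}. Local exclusion for a weighted form was used by Frank and Seiringer \cite{FS12}, for a different, three-dimensional model that is nonnegative by construction. Lemma~\ref{L4} combines the arguments of \cite{LiY} and \cite{Ru}, and is a crude form of an inequality in \cite{FLLS}.

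We do not determine the best constant $C$ in \eqref{I1}. The error in \eqref{I2} is not expected to be optimal, since the next predicted term has order $\rho^2L^{-2}$.

The paper has four further sections. In \S\ref{S2} we construct the distorted Brownian motions and prove one-particle estimates for them. In \S\ref{S3} we define the gas, decompose its energy and control crowded configurations. Trial states are built in \S\ref{S4}. The main theorems are stated and proved in \S\ref{S5}.

We write $B(x,r)$ for an open disc, $\ell_Q$ for the side of a square $Q$, and $\ln_+$ for the positive part of $\ln$. The letter $C$ denotes a positive constant that may change from line to line, and $X\lesssim X'$ means $X\le CX'$. Unless we say otherwise, constants depend only on $q$ and on any exponent $p$ that appears.

\section{Distorted Brownian motions on $\bR^2$ with many centres}\label{S2}

Put $k:=4q$ and $\eta:=1/k$. Throughout this section we fix $R>0$, $g\in(0,1]$ and a finite set $Y\subset\bR^2$ of centres. No constant depends on $R$, $g$ or $Y$.

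\subsection{The density function}

Fix a smooth radial probability density $\nu$ supported in $\{\frac12<|x|<1\}$, and set
\[
\varphi(x):=\int\ln_+\frac{|x'|}{|x|}\,\nu(x')\,dx'=-\ln|x|+(\ln|\cdot|*\nu)(x).
\]
Away from $0$, the function $\varphi$ is smooth and $\Delta\varphi=2\pi\nu$. Moreover $\varphi\geq0$ and
\begin{equation}\label{phi}
\ln_+\frac1{|x|}-1\le\varphi(x)\le\ln_+\frac1{|x|},\qquad
\varphi(x)=\ln\frac1{|x|}-b\quad\text{for }|x|\le\tfrac12,
\end{equation}
with a constant $b\in(0,1)$.

For $x\in\bR^2$ and $y\in Y$ define
\begin{align*}
\delta_Y(x)&:=\min\big\{R,\ \inf\{t>0:\ \overline{B(x,t)}\text{ contains more than $k$ points of }Y\}\big\},\\
d_Y(y)&:=\min\{R,\ \operatorname{dist}(y,Y\setminus\{y\})\},\\
e_Y(y)&:=\delta_Y(y)^{-\eta}\,d_Y(y)^{\eta-2},\qquad r_y:=\tfrac14\,\delta_Y(y)^{\eta}\,d_Y(y)^{1-\eta}.
\end{align*}
We drop the subscript $Y$ when it is clear. The function $\delta$ is $1$-Lipschitz, and $B(x,\delta(x))$ contains at most $k$ centres. Since $d(y)\le\delta(y)\le R$, we have $r_y\le\delta(y)/4$ and $R^{-2}\le r_y^{-2}\le16e(y)$. Adding points to $Y$ can only increase $e_Y(y)$.

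Let $D_y:=B(y,r_y)$ and $\varphi_y(x):=\varphi((x-y)/r_y)$. The density function is
\begin{equation}\label{F}
F:=1+g\sum_{y\in Y}\varphi_y\ \ge1 .
\end{equation}
Outside $Y$ its Laplacian equals
\[
U:=\sum_{y\in Y}U_y,\qquad U_y(x):=2\pi g\,r_y^{-2}\,\nu\big((x-y)/r_y\big).
\]

\begin{lemma}\label{L1}
The following hold.
\begin{itemize}
\item[\rm(i)] Every point lies in at most $k$ of the discs $D_y$.
\item[\rm(ii)] Near $y\in Y$, $F(x)-g\ln(a'_y/|x-y|)$ is smooth and vanishes at $y$, for some number $a'_y\le R\re^{1/g}$.
\item[\rm(iii)] For every square $Q$ and $1\le p<\infty$, $\|F\|_{L^p(Q)}\lesssim\ell_Q^{2/p}\inf_QF$.
\item[\rm(iv)] For $1\le p<\infty$ and $y\in Y$,
\[
\int(F-1)^p\lesssim g^pR^2\,\#Y,\quad \int(F-1)U_y\lesssim g^2R^2e(y),\quad\int F^2U_y^2\lesssim g^2e(y).
\]
\end{itemize}
\end{lemma}

\begin{proof}
(i) If $x\in D_y$, then $\frac34\delta(y)\le\delta(x)\le\frac54\delta(y)$. Hence $y\in B(x,\delta(x))$, and this disc contains at most $k$ centres.

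(ii) By \eqref{phi}, the expansion holds with
\[
\ln a'_y=\frac1g+\ln r_y-b+\sum_{z\ne y}\varphi_z(y).
\]
At most $k-1$ terms of the sum are nonzero. For each of them, $\delta(z)\le\frac43\delta(y)$ and $d(y),d(z)\le|y-z|$. Therefore
\[
\frac{r_z}{|y-z|}\le\frac14\Big(\frac{\delta(z)}{|y-z|}\Big)^\eta\le\Big(\frac{\delta(y)}{d(y)}\Big)^\eta .
\]
Since $(k-1)\eta=1-\eta$, the sum is at most $(1-\eta)\ln(\delta(y)/d(y))$. This equals $\ln(\delta(y)/4)-\ln r_y$, which proves (ii).

(iii) Write $\ell=\ell_Q$ and let $Q'$ be the concentric square of side $5\ell$. Only discs $D_y$ that meet $Q$ matter. Those with $r_y\le\ell$ lie in $Q'$, so by (i)
\[
\int\Big(\sum_{r_y\le\ell}\varphi_y\Big)^p\le k^{p-1}\sum_{r_y\le\ell}\int\varphi_y^p\lesssim\sum_{r_y\le\ell}r_y^2\lesssim\ell^2 .
\]
Each of the other discs covers an area at least $\pi\ell^2$ of $Q'$, so there are at most $8k$ of them. For $x,x'\in Q$, \eqref{phi} gives
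\[
\varphi_y(x)\le\varphi_y(x')+1+\ln\big(1+2\ell/|x-y|\big).
\]
Thus $F\le\inf_QF+G$ on $Q$, with $\|G\|_{L^p(Q)}\lesssim\ell^{2/p}$. As $F\ge1$, (iii) follows.

(iv) The first bound follows from (i) as in the proof of (iii). Write $\delta=\delta(y)$ and $d=d(y)$. If $D_z$ meets $D_y$, then $\delta(z)\le\frac53\delta$, so $r_z\le\delta$ and $|z-y|<\delta$. There are at most $k$ such $z$, and each satisfies $\varphi_z(x)\le\ln_+(\delta/|x-z|)$. Hence
\[
\frac1{|D_y|}\int_{D_y}(F-1)^2\lesssim g^2\Big(1+\ln\frac\delta{r_y}\Big)^2\lesssim g^2\Big(\frac\delta d\Big)^\eta .
\]
The other two bounds now follow from $U_y\lesssim gr_y^{-2}1_{D_y}$, together with $(\delta/d)^{\eta/2}\le\delta^2e(y)$ and $r_y^{-2}(\delta/d)^\eta=16e(y)$. \qed
\end{proof}

\subsection{The $h$-transform}

For an open set $O\subset\bR^2$ and a function $\psi$ with $\psi/F\in H^1(O)$, put
\[
\fe_O(\psi):=\int_OF^2|\nabla(\psi/F)|^2,\qquad\fe:=\fe_{\bR^2}.
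\]
This is the energy of $\psi/F$ for the distorted Brownian motion with density $F^2$.

\begin{lemma}\label{L2}
Let $\psi$ have compact support and be smooth outside $Y$. Suppose that near each $y\in Y$,
\[
\psi(x)=f(x)\ln(a_y/|x-y|)+\tilde f(x),
\]
where $f,\tilde f$ are smooth, $\tilde f(y)=0$ and $a_y\ge R\re^{1/g}$. Then $\psi/F\in H^1(\bR^2)$ and
\[
-\Re\int_{\bR^2\setminus Y}\bar\psi\,\Delta\psi\ \ge\ \fe(\psi)-\int\frac UF|\psi|^2 .
\]
\end{lemma}

\begin{proof}
Let $u:=\psi/F$. Outside $Y$ we have
\[
-\bar\psi\Delta\psi=-\bar u\operatorname{div}(F^2\nabla u)-\frac UF|\psi|^2 .
\]
As $r=|x-y|\to0$, Lemma~\ref{L1}(ii) gives $u\to f(y)/g$ and
\[
F^2\nabla u=F\nabla\psi-\psi\nabla F=g\,f(y)\ln\frac{a_y}{a'_y}\cdot\frac{x-y}{r^2}+O(\ln^2r).
\]
So $u$ is bounded and $F\nabla u\in L^2$, whence $u\in H^1(\bR^2)$. Integrate by parts outside small discs around the centres. The boundary term at $y$ tends to $2\pi|f(y)|^2\ln(a_y/a'_y)$, which is nonnegative. \qed
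\end{proof}

\subsection{Local and global energy inequalities}

\begin{lemma}\label{L3}
Let $Q$ be a square, $z\in\bR^2$ and $\psi/F\in H^1(Q)$. Then
\begin{align}
\inf_{\lambda\in\mathbb C}\|\psi-\lambda F\|_{L^2(Q)}^2&\lesssim\ell_Q^2\,\fe_Q(\psi),\label{P}\\
\ell_Q^{-\eta}\int_Q|x-z|^{\eta-2}|\psi|^2&\lesssim\fe_Q(\psi)+\ell_Q^{-2}\|\psi\|_{L^2(Q)}^2 .\label{S}
\end{align}
\end{lemma}

\begin{proof}
Let $u=\psi/F$, let $u_Q$ be its mean on $Q$, and let $p\ge2$. All norms are taken on $Q$. Lemma~\ref{L1}(iii) and the ordinary Poincar\'e--Sobolev inequality give
\[
\|\psi-u_QF\|_p\le\|F\|_{2p}\|u-u_Q\|_{2p}\lesssim\ell_Q^{2/p}\inf_QF\cdot\|\nabla u\|_2\le\ell_Q^{2/p}\fe_Q(\psi)^{1/2}.
\]
The case $p=2$ is \eqref{P}. Similarly $\|u_QF\|_p\lesssim\ell_Q^{2/p-1}\|\psi\|_2$. Adding the two bounds for $p=8/\eta$ and applying H\"older's inequality gives \eqref{S}. \qed
\end{proof}

\begin{lemma}\label{L4}
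Let $\Phi\in L^2(\bR^{2n})$ be normalized and antisymmetric, with one-particle density $\varrho$, and suppose that
\[
T:=\sum_{i=1}^n\int F(x_i)^2\big|\nabla_i\big(\Phi/F(x_i)\big)\big|^2<\infty .
\]
Let $W\ge0$, $\mu\ge0$ and $0<\theta\le1$, and put $V:=F^2W+\mu(F^2-1)$. If $\varrho$ vanishes outside a set $\Lambda$ of finite area, then
\[
T-\int W\varrho\ \ge\ \mu n-\frac{\mu^2|\Lambda|}{8\pi}-(1+\theta)\frac\mu{4\pi}\int V-\frac1{4\theta}\int V^2 .
\]
\end{lemma}

\begin{proof}
Let $\gamma$ be the one-particle density matrix of $\Phi$. The Pauli principle gives $0\le\gamma\le1$. Since $F\ge1$, the operator $\tilde\gamma:=F^{-1}\gamma F^{-1}$ also satisfies $0\le\tilde\gamma\le1$, and $T\ge\Tr(-\Delta)\tilde\gamma$. Its density is $\tilde\varrho=\varrho/F^2$. Hence
\begin{equation}\label{tr}
T-\int W\varrho\ge\mu n+\Tr(-\Delta-\mu)\tilde\gamma-\int V\tilde\varrho .
\end{equation}
The momentum density of $\tilde\gamma$ is at most $|\Lambda|/(2\pi)^2$. So momenta with $|p|^2\le\mu$ contribute at least $-\mu^2|\Lambda|/(8\pi)$ to the trace.

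The other momenta contribute $\int_\mu^\infty dE\int\tilde\varrho_E$. Here $\tilde\varrho_E$ is the density of $P_E\tilde\gamma P_E$, and $P_E$ is the projection onto $|p|^2>E$. The density of $(1-P_E)\tilde\gamma(1-P_E)$ is at most $E/(4\pi)$. With $\beta:=(1+\theta)/(4\pi)$, the triangle inequality therefore gives
\[
\tilde\varrho\le\Big(\sqrt{E/(4\pi)}+\sqrt{\tilde\varrho_E}\Big)^2\le\beta E+(1+\theta^{-1})\tilde\varrho_E .
\]
It follows that
\[
\int_\mu^\infty\tilde\varrho_E\,dE\ge\frac{\theta}{2\beta(1+\theta)}(\tilde\varrho-\beta\mu)_+^2\ge\theta(\tilde\varrho-\beta\mu)_+^2 .
\]
Insert this into \eqref{tr} and use $V\tilde\varrho\le\beta\mu V+\theta(\tilde\varrho-\beta\mu)_+^2+V^2/(4\theta)$. \qed
\end{proof}

\section{Fermi mixtures with point interactions}\label{S3}

\subsection{Definition}

Let $s(i)$ be the species of particle $i$, and let $H_0:=-\sum_ic_{s(i)}\Delta_i$. Greek letters $\alpha=\{i,j\}$ denote pairs with $s(i)\ne s(j)$. We write
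\[
x_\alpha:=x_i-x_j,\quad a_\alpha:=a_{s(i)s(j)},\quad\pi_\alpha:=\{x_\alpha=0\},\quad\Sigma:=\bigcup_{\alpha\ne\beta}\pi_\alpha\cap\pi_\beta .
\]
A function is called \emph{fermionic} if it is antisymmetric in the variables of each species.

\begin{definition}
For an open set $\Lambda\subset\bR^2$, let $\cD(\Lambda)$ be the class of functions $\Psi$ such that
\begin{itemize}
\item[\rm(i)] $\Psi$ has compact support in $\Lambda^N\setminus\Sigma$ and is smooth outside $\bigcup_\alpha\pi_\alpha$;
\item[\rm(ii)] near each $\pi_\alpha$, $\Psi=f_\alpha\ln(a_\alpha/|x_\alpha|)+\tilde f_\alpha$, where $f_\alpha,\tilde f_\alpha$ are smooth and $\tilde f_\alpha=0$ on $\pi_\alpha$.
\end{itemize}
For such $\Psi$ put $\cE(\Psi):=\Re\int\bar\Psi H_0\Psi$, the integral being taken outside $\bigcup_\alpha\pi_\alpha$. The ground state energy in $\Lambda$ is
\[
E(\Lambda)=E(N_1,\dots,N_q;\Lambda):=\inf\{\cE(\Psi):\ \Psi\in\cD(\Lambda)\text{ fermionic},\ \|\Psi\|_2=1\}.
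\]
\end{definition}

Near $\pi_\alpha$ we have $\Psi=O(|\ln|x_\alpha||)$ and $\Delta_i\Psi=O(|x_\alpha|^{-1})$. So $\Psi\in L^p$ for all $p<\infty$, and each $\bar\Psi\Delta_i\Psi$ is integrable.

\subsection{Relation to the standard Hamiltonian}

We check that $E(\bR^2)$ is the bottom of the spectrum of the usual Hamiltonian. In this subsection only, rescale each $x_i$ so that $H_0=-\Delta$. Choose orthonormal coordinates $(z_\alpha,w_\alpha)$ with $z_\alpha\in\bR^2$ and $\pi_\alpha=\{z_\alpha=0\}$. Then $a_\alpha/|x_\alpha|=\tilde a_\alpha/|z_\alpha|$, where $4\re^{-2\gamma_{\rm E}}\tilde a_\alpha^{-2}$ is the binding energy $B_\alpha$ of the pair.

Let $S_\alpha$ be restriction to $\pi_\alpha$ and $G:=(\lambda-\Delta)^{-1}$, with $\lambda>0$. Put
\[
\Gamma_{\alpha\alpha}:=\frac1{4\pi}\ln\frac{\lambda-\Delta_{w_\alpha}}{B_\alpha},\qquad\Gamma_{\alpha\beta}:=-S_\alpha GS_\beta^*\quad(\alpha\ne\beta).
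\]
We use the following facts from \cite{DFT}; see \cite{GH} for arbitrary masses. The operators $\Gamma_{\alpha\beta}$, $\alpha\ne\beta$, are bounded on $L^2$. Consider the functions $\Psi=\phi+\sum_\alpha GS_\alpha^*\xi_\alpha$, where $\phi\in H^1$ and the charge $\xi_\alpha$ is in the form domain of $\Gamma_{\alpha\alpha}$. On them, the form
\[
\mathfrak q(\Psi):=\|\nabla\phi\|^2+\lambda\|\phi\|^2+\langle\xi,\Gamma\xi\rangle-\lambda\|\Psi\|^2
\]
is closed and bounded below. The Hamiltonian $H$ is the operator of this form, restricted to fermionic functions.

\begin{lemma}\label{L5}
The class $\cD(\bR^2)$ is a core for $\mathfrak q$, and $\mathfrak q=\cE$ on it. Consequently $\inf\operatorname{spec}H=E(\bR^2)$.
\end{lemma}

\begin{proof}
Let $\xi_\alpha\in C_c^\infty(\pi_\alpha\setminus\Sigma)$. Let $\chi$ be a smooth cutoff that equals $1$ near $0$ and has sufficiently small support. Then
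\[
\Psi_1:=\frac1{2\pi}\sum_\alpha\chi(z_\alpha)\ln(\tilde a_\alpha/|z_\alpha|)\,\xi_\alpha(w_\alpha)\in\cD(\bR^2).
\]
In the sense of distributions, $(\lambda-\Delta)\Psi_1=h+\sum_\alpha S_\alpha^*\xi_\alpha$. Here $h\in L^2$ is $(\lambda-\Delta)\Psi_1$ computed pointwise. Thus $\Psi_1$ has charges $\xi$ and regular part $\phi_1=Gh\in H^2$.

The Fourier transform of $GS_\alpha^*\xi_\alpha$ in $w_\alpha$ is $(2\pi)^{-1}K_0(\sqrt{\lambda+|p|^2}\,|z_\alpha|)\hat\xi_\alpha(p)$. Letting $z_\alpha\to0$ and using $K_0(r)=\ln(2/r)-\gamma_{\rm E}+o(1)$, we obtain $S_\alpha\phi_1=(\Gamma\xi)_\alpha$. Hence $\mathfrak q(\Psi',\Psi_1)+\lambda\langle\Psi',\Psi_1\rangle=\langle\Psi',h\rangle$ for every $\Psi'$ in the form domain.

Any $\Psi\in\cD(\bR^2)$ can be written as $\Psi_1+\Psi_2$, with $\xi_\alpha=2\pi f_\alpha|_{\pi_\alpha}$. At distance $r$ from the planes, $\Psi_2=O(r|\ln r|)$ and $\nabla\Psi_2=O(|\ln r|)$. Thus $\Psi_2\in H^1$ and
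\[
\mathfrak q(\Psi)=-\Re\int(\bar\Psi_1+2\bar\Psi_2)\Delta\Psi_1+\int|\nabla\Psi_2|^2=\cE(\Psi).
\]
The last equality is Green's formula, in which the boundary terms are $O(r\ln^2r)$.

Finally, subspaces of codimension two have zero $H^1$-capacity. Hence $C_c^\infty(\pi_\alpha\setminus\Sigma)$ is dense in $H^1(\pi_\alpha)$, and so in the form domain of $\Gamma_{\alpha\alpha}$. Likewise $C_c^\infty(\bR^{2N}\setminus\bigcup_\alpha\pi_\alpha)$ is dense in $H^1$. Approximating first the charges and then the regular part shows that $\cD(\bR^2)$ is a core. Antisymmetrization preserves this class and is continuous in the form norm. \qed
\end{proof}

\subsection{Decomposition into distorted Brownian motions}

For the rest of this section fix $g\in(0,1]$ and a normalized fermionic $\Psi\in\cD(\bR^2)$, and put
\begin{equation}\label{R}
R:=a\,\re^{-1/g}.
\end{equation}
Write $\langle\,\cdot\,\rangle$ for expectation with respect to $|\Psi|^2dx$. Let $X=\{x_1,\dots,x_N\}$, and let $Y_s\subset X$ be the set of positions of the particles that are not of species $s$. Let $F_s$ and $U_s$ be the functions of \S\ref{S2} for $Y=Y_s$. They do not depend on the positions of the particles of species $s$. Define
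\[
\cT_s:=\sum_{s(i)=s}\int F_s(x_i)^2\Big|\nabla_i\frac{\Psi}{F_s(x_i)}\Big|^2,\qquad
\cW_s:=\Big\langle\sum_{s(i)=s}\frac{U_s(x_i)}{F_s(x_i)}\Big\rangle,
\]
and $\cT:=\sum_s\cT_s$.

\begin{proposition}\label{P1}
The quantities $\cT_s$ and $\cW_s$ are finite, and
\[
\cE(\Psi)\ge\sum_sc_s(\cT_s-\cW_s).
\]
\end{proposition}

\begin{proof}
We have $U_s\lesssim\sum_{x\in X}e_X(x)$. If $x'$ and $x''$ are the nearest and second nearest neighbours of $x$, then
\[
e_X(x)\le\big(R^{\eta-2}+|x-x'|^{\eta-2}\big)\big(R^{-\eta}+|x-x''|^{-\eta}\big),
\]
where terms for missing neighbours are omitted. So $\sum_xe_X(x)\in L^p_{\rm loc}(\bR^{2N})$ for some $p>1$, and $\cW_s<\infty$.

Now fix distinct positions for all particles except $i$. As a function of $x_i$, $\Psi$ satisfies the hypotheses of Lemma~\ref{L2} with $Y=Y_{s(i)}$, because of \eqref{R}. Integrate the resulting inequality over the other variables, multiply by $c_{s(i)}$ and sum over $i$. \qed
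\end{proof}

\subsection{Crowded configurations}

The next estimate controls the configurations in which the potentials $U_s$ are large. Put
\[
\cN:=\Big\langle\sum_{x\in X:\ d_X(x)<R}e_X(x)\Big\rangle .
\]

\begin{proposition}\label{P2}
We have $\cN\lesssim\cT+(N-N_1)R^{-2}$.
\end{proposition}

\begin{proof}
For $\omega\in[0,8R)^2$, consider the grid of squares of side $8R$ shifted by $\omega$. These are the squares of generation $0$. \emph{Split} a square into its four quarters if it contains more than $k$ points of $X$, and repeat this with the quarters. For almost every configuration the procedure stops. Call the nonempty squares that are not split \emph{leaves}. A leaf is \emph{active} unless it has generation $0$ and contains just one point. Set
\[
Z_\omega:=\sum_{Q\text{ active}}\ \sum_{x\in X\cap Q}\Big(\ell_Q^{-2}+\sum_{x'\in X\cap Q,\ x'\ne x}\ell_Q^{-\eta}|x-x'|^{\eta-2}\Big).
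\]

\emph{Step 1: the average of $Z_\omega$ over $\omega$ dominates the sum in $\cN$.} Let $x\in X$, write $\delta=\delta_X(x)$ and $d=d_X(x)$, and suppose that $d<R$. Let $Q$ be the leaf containing $x$. If $Q$ has a parent, then the parent contains more than $k$ points, so $\ell_Q\ge\delta/4$. This bound also holds if $Q$ has generation $0$.

Consider the generation whose side lies in $[8\delta,16\delta)$. For uniformly distributed $\omega$, the square of that generation containing $x$ contains $\overline{B(x,\delta)}$ with probability at least $9/16$. On this event $Q$ is active and $\ell_Q\le8\delta$. Indeed, if $\delta<R$, that square is split. If $\delta=R$, it has generation $0$ and contains a second point. When $d\ge\delta/64$, it follows that $\ell_Q^{-2}\gtrsim e_X(x)$ on this event.

Suppose now that $d<\delta/64$, and let $x'$ be the nearest neighbour of $x$. The finest generation with side at least $\delta/4$ separates $x$ from $x'$ with probability at most $4\sqrt2\,d/\delta<1/8$. So with probability at least $7/16$, $Q$ is active, $\ell_Q\le8\delta$ and $x'\in Q$. In that case $\ell_Q^{-\eta}d^{\eta-2}\gtrsim e_X(x)$. Summing over $x$ completes Step 1.

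\emph{Step 2: for fixed $\omega$, $\langle Z_\omega\rangle\lesssim\cT+(N-N_1)R^{-2}$.} Moving the particles inside their leaves does not change the leaves. So, up to a null set, configuration space is a countable disjoint union of cells $\Omega=Q_1\times\dots\times Q_N$, on which $Q_i$ is the leaf of particle $i$.

Fix a cell and let $P:=\int_\Omega|\Psi|^2$. For a leaf $Q$, let $T_Q$ be the part of $\cT$ that comes from integration over $\Omega$ and from the particles in $Q$. A leaf holds at most $k$ particles, so \eqref{S} gives
\begin{equation}\label{cell}
\int_\Omega Z_\omega|\Psi|^2\lesssim\sum_{Q\text{ active}}\big(T_Q+\ell_Q^{-2}P\big).
\end{equation}

Call a leaf \emph{good} if it holds two particles $i,j$ of the same species $s$. In that case freeze the other variables, and let $\Pi$ be the orthogonal projection onto $F_s$ in $L^2(Q)$. Antisymmetry gives $\Pi_i\Pi_j\Psi=0$. Hence $\|\Psi\|^2\le\|(1-\Pi_i)\Psi\|^2+\|(1-\Pi_j)\Psi\|^2$ in $L^2(Q\times Q)$. By \eqref{P},
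\begin{equation}\label{good}
\ell_Q^{-2}P\lesssim T_Q\qquad\text{for every good leaf }Q.
\end{equation}

A split square has more than $4q$ points, so one of its quarters has more than $q$. That quarter is either a good leaf or is split again. Hence every split square contains a good leaf. Summing a geometric series over the ancestors of each good leaf, we get
\[
\sum_{Q\text{ leaf of positive generation}}\ell_Q^{-2}\le16\sum_{Q\text{ split}}\ell_Q^{-2}\le\frac{16}3\sum_{Q\text{ good}}\ell_Q^{-2}.
\]
An active leaf of generation $0$ is either good or contains a particle not of species $1$. Therefore
\[
\sum_{Q\text{ active}}\ell_Q^{-2}\lesssim\sum_{Q\text{ good}}\ell_Q^{-2}+(N-N_1)R^{-2}.
\]
Combine this with \eqref{cell} and \eqref{good}, and sum over the cells. This proves Step 2, and averaging over $\omega$ proves the proposition. \qed
\end{proof}

\section{Trial states}\label{S4}

Upper bounds will be obtained by putting a moderate number of particles in each of many squares. Fix a smooth radial $\zeta:\bR^2\to[0,1]$ that equals $1$ for $|x|\le2$ and $0$ for $|x|\ge3$. For $r>0$ define
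\[
\Theta_r:=\prod_{\alpha\ne\beta}\big(1-\zeta(x_\alpha/r)\,\zeta(x_\beta/r)\big).
\]
This function is symmetric within each species and vanishes when two different pairs both have $|x_\alpha|\le 2r$. If $1_{\alpha\beta}$ is the indicator of $\{|x_\alpha|,|x_\beta|\le3r\}$, then
\begin{equation}\label{Theta}
1-\Theta_r+r|\nabla\Theta_r|\lesssim\sum_{\alpha\ne\beta}1_{\alpha\beta}.
\end{equation}

\begin{lemma}\label{L6}
If $\Lambda$ and $\Lambda'$ are disjoint open sets, then
\[
E\big((N_s+N'_s)_s;\Lambda\cup\Lambda'\big)\le E\big((N_s)_s;\Lambda\big)+E\big((N'_s)_s;\Lambda'\big).
\]
\end{lemma}

\begin{proof}
Take normalized fermionic $\Psi\in\cD(\Lambda)$ and $\Psi'\in\cD(\Lambda')$, and put $\Phi:=\Psi\otimes\Psi'$. Then $\Theta_r\Phi\in\cD(\Lambda\cup\Lambda')$, and integration by parts gives
\[
\cE(\Theta_r\Phi)=\Re\int\Theta_r^2\,\bar\Phi H_0\Phi+\sum_ic_{s(i)}\int|\nabla_i\Theta_r|^2|\Phi|^2 .
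\]
As $r\to0$, the first term tends to $\cE(\Psi)+\cE(\Psi')$. The second is $O(r^{-2}(r^4)^{3/4})$, by \eqref{Theta} and $\Phi\in L^8$. Different assignments of the particles to $\Lambda$ and $\Lambda'$ have disjoint supports, so antisymmetrizing does not change the Rayleigh quotient. \qed
\end{proof}

\begin{proposition}\label{P3}
There are absolute constants $A,C\ge1$ with the following property. Let $\Lambda$ be a square of side $\ell$, let $n=\sum_sn_s\ge1$, and let $0<r\le a/\re$. Suppose that $\tau:=n^A(r/\ell)^{1/2}\le1/C$, and put $g_{st}:=1/(\ln(a_{st}/r)+b)$. Then
\[
\ell^2E\big((n_s)_s;\Lambda\big)\le\sum_sc_s\big(2\pi n_s^2+Cn_s^{3/2}\big)-2\pi\sum_{s<t}g_{st}(c_s+c_t)n_sn_t+C\tau\max_sc_s .
\]
\end{proposition}

\begin{proof}
By scaling we may take $\Lambda=(0,1)^2$. For each species, form the normalized Slater determinant of the $n_s$ lowest Dirichlet eigenfunctions $2\sin(\pi px^{(1)})\sin(\pi p'x^{(2)})$. Let $\Phi$ be the product of these determinants. Counting lattice points gives
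\begin{equation}\label{free}
\sum_{s(i)=s}\|\nabla_i\Phi\|^2\le2\pi n_s^2+Cn_s^{3/2}.
\end{equation}

For $\alpha=\{i,j\}$ write $g_\alpha:=g_{s(i)s(j)}\le1$ and $c_\alpha:=c_{s(i)}+c_{s(j)}$. Put $\Theta:=\Theta_r$ and
\[
J:=1+\sum_\alpha g_\alpha\,\varphi(x_\alpha/r),\qquad\Psi:=J\Theta\Phi .
\]
Where $|x_\alpha|<r/2$ and $\Theta\ne0$, we have $J=g_\alpha\ln(a_\alpha/|x_\alpha|)$. So $\Psi$ is fermionic and satisfies the conditions defining $\cD(\Lambda)$, except that its support reaches the boundary. With $\nu_r:=r^{-2}\nu(\cdot/r)$, integration by parts as in Lemma~\ref{L2} gives
\begin{equation}\label{trial}
\cE(\Psi)=\sum_ic_{s(i)}\|J\nabla_i(\Theta\Phi)\|^2-2\pi\sum_\alpha g_\alpha c_\alpha\int\nu_r(x_\alpha)\,J\,\Theta^2\Phi^2 .
\end{equation}
To be precise, \eqref{trial} holds when $\Phi$ is replaced by a fermionic function in $C_c^\infty(\Lambda^n)$. Since $\Phi$ is the $W^{1,4}$-limit of such functions, the right side of \eqref{trial}, divided by $\|\Psi\|^2$, is an upper bound for $E$.

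Let $\Xi$ be $\Phi$ or one of its first partial derivatives. In each variable, $\Xi$ lies in the span of at most $n$ orthonormal functions bounded by $2$. Thus $\sup_{x_i}|\Xi|^2\le4n\int|\Xi|^2dx_i$, and similarly for two variables. For $v,v'\ge0$ and $\alpha\ne\beta$, it follows that
\begin{equation}\label{sup}
\begin{aligned}
\int v(x_\alpha)|\Xi|^2&\le4n\|v\|_1\|\Xi\|^2,\\
\int v(x_\alpha)v'(x_\beta)|\Xi|^2&\le16n^2\|v\|_1\|v'\|_1\|\Xi\|^2 .
\end{aligned}
\end{equation}

In the rest of this proof, $O(\cdot)$ may contain a fixed power of $n$. By \eqref{sup},
\[
\|(J-1)\Xi\|=O(r),\qquad\int J^8\Phi^2=O(1),\qquad\int1_{\alpha\beta}\Phi^2=O(r^4).
\]
Together with \eqref{Theta} and H\"older's inequality, these give $\|\Psi\|=1+O(r)$ and $\|J\Phi\nabla\Theta\|^2=O(r^{-2}r^3)$. Hence
\[
\|J\nabla_i(\Theta\Phi)\|^2\le\|\nabla_i\Phi\|^2+O(r^{1/2}).
\]

In the last term of \eqref{trial} we use $J\ge1$. Replacing $\Theta^2$ by $1$ then costs $O(r^2)$. The one-particle densities $\varrho_s$ of $\Phi$ are Lipschitz with constant $O(1)$. So the pairs formed by species $s$ and $t$ contribute
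\[
\iint\nu_r(x-y)\varrho_s(x)\varrho_t(y)\,dx\,dy=\int\varrho_s\varrho_t+O(r)\ge n_sn_t+O(r).
\]
The last step holds because $\int_0^14\sin^2(\pi px)\sin^2(\pi p'x)\,dx\ge1$ for all $p,p'\ge1$. Now use \eqref{free} and divide by $\|\Psi\|^2$. \qed
\end{proof}

\section{Stability and the ground state energy}\label{S5}

Recall that $M=\max_{s,t}m_s/m_t$, $B=\max_{s\ne t}B_{st}$ and $a=\min_{s\ne t}a_{st}$. The species may be labelled in any order.

\begin{theorem}\label{T1}
There is a constant $C$, depending only on $q$, such that for all masses, scattering lengths and particle numbers,
\begin{equation}\label{stab}
\inf\operatorname{spec}H\ge-\re^{C\sqrt M}\,B\,(N-N_1).
\end{equation}
Moreover, there are absolute constants $c,M_0>0$ such that for $q=2$, $m_1=Mm_2$ with $M\ge M_0$, $N_1=\lfloor\sqrt M\rfloor$ and $N_2=1$,
\begin{equation}\label{sharp}
\inf\operatorname{spec}H\le-\re^{c\sqrt M}B .
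\end{equation}
\end{theorem}

\begin{remark}
For $q=2$ and $N_2=1$, \eqref{stab} is independent of $N_1$. This is the stability of the planar Fermi polaron for all masses. The relation $N_1\approx\sqrt M$ in \eqref{sharp} is the one found in the mean-field study \cite{GTP} of heavy fermions bound by one light particle.
\end{remark}

\begin{theorem}\label{T2}
There are constants $C$ and $L_0$, depending only on $q$, the masses and the ratios $a_{st}/a$, with the following property. Let $\Lambda$ be a square, and put $\rho_s:=N_s/|\Lambda|$, $\rho:=N/|\Lambda|$ and $L:=\ln(\rho a^2)$. If $L\ge L_0$ and $N\ge L^4$, then
\begin{equation}\label{eos}
\bigg|\frac{E(\Lambda)}{|\Lambda|}-\sum_s2\pi c_s\rho_s^2+\frac{4\pi}L\sum_{s<t}(c_s+c_t)\rho_s\rho_t\bigg|\le C\rho^2L^{-4/3}.
\end{equation}
\end{theorem}

\begin{remark}
The estimate is uniform in $\Lambda$, so it holds in the thermodynamic limit. For two species with equal masses and densities, it says that the ideal gas energy is multiplied by $1-1/\ln(k_Fa)+o(1/\ln(k_Fa))$, where $k_F=\sqrt{2\pi\rho}$.
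\end{remark}

We prove the four inequalities separately. Write $c_-:=\min_sc_s$ and $c_+:=\max_sc_s=Mc_-$. In the lower bounds, $\Psi$ is a normalized fermionic element of $\cD(\bR^2)$ and we use the notation of \S\ref{S3}. We apply Lemma~\ref{L4} to species $s$ by freezing $Y_s$, normalizing the resulting function, and then averaging over $Y_s$.

\begin{proof}[of \eqref{stab}]
For $s\ne1$, let $U_s^*$ be the sum of the $U_y$ over those $y\in Y_s$ with $d_{Y_s}(y)<R$. The other centres have $r_y=R/4$, so $U_s-U_s^*\lesssim gR^{-2}$. For $s=1$ put $U_1^*:=U_1$.

We have $e_{Y_s}\le e_X$ on $Y_s$, and $e_X(y)=R^{-2}$ when $d_X(y)=R$. Also $\#Y_1=N-N_1$. Hence Lemma~\ref{L1}(i) and (iv) give, for every $s$,
\[
\Big\langle\int(F_sU_s^*)^2\Big\rangle\lesssim g^2\big(\cN+(N-N_1)R^{-2}\big).
\]
Apply Lemma~\ref{L4} with $\mu=0$, $\theta=1$ and $W=2U_s^*/F_s$, and then Proposition~\ref{P2}. Since $N_s\le N-N_1$ for $s\ne1$, we obtain
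\[
\cW_s\le\tfrac12\cT_s+Cg^2\cT+C(N-N_1)R^{-2}.
\]
By Proposition~\ref{P1},
\[
\cE(\Psi)\ge\big(\tfrac12c_--Cg^2c_+\big)\cT-Cc_+(N-N_1)R^{-2}.
\]
Choose $g=g_0M^{-1/2}$, with $g_0=g_0(q)\le1$ so small that the coefficient of $\cT$ is nonnegative. By \eqref{R},
\[
c_+R^{-2}=Mc_-a^{-2}\re^{2/g}\lesssim M\re^{2\sqrt M/g_0}B .
\]
Lemma~\ref{L5} now gives \eqref{stab}. \qed
\end{proof}

\begin{proof}[of \eqref{sharp}]
Let $n_1=\lfloor\sqrt M\rfloor$, $n_2=1$ and $n=n_1+1$. Since $c_1n_1^2\le c_2=c_+$, the first sum in Proposition~\ref{P3} is at most $C_1c_2$, with an absolute constant $C_1$. Choose
\[
g_{12}=\frac{C_1+2}{2\pi n_1},\qquad r=a\,\re^{b-1/g_{12}},\qquad\ell=r\,n^{2A+2}.
\]
Then $\tau=1/n$. For large $M$ the proposition applies and gives $E(\bR^2)\le E(\Lambda)\le-c_2\ell^{-2}$. Finally,
\[
c_2\ell^{-2}\gtrsim B\,n^{-4A-4}\exp\Big(\frac{4\pi n_1}{C_1+2}\Big),
\]
which is at least $B\re^{c\sqrt M}$ for large $M$. \qed
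\end{proof}

In the remaining two proofs, constants may depend on the parameters listed in Theorem~\ref{T2}.

\begin{proof}[of the lower bound in \eqref{eos}]
Let $\Psi\in\cD(\Lambda)$. Put $\theta:=L^{-1/3}$ and choose $g$ in \eqref{R} so that $\rho R^2=\theta$. Then $g=2/(L+\frac13\ln L)\le2/L$. Let $0<\eps\le\frac12$, to be fixed below.

Apply Lemma~\ref{L4} to species $s$ with $\mu=4\pi\rho_s$ and $W=U_s/((1-\eps)F_s)$, so that
\[
V=\frac{F_sU_s}{1-\eps}+\mu(F_s^2-1),\qquad\mu N_s-\frac{\mu^2|\Lambda|}{8\pi}=2\pi\rho_sN_s .
\]
Write $\sigma_s:=\sum_{y\in Y_s}e_{Y_s}(y)$. Since $\int U_y=2\pi g$, Lemma~\ref{L1} gives
\begin{align*}
(1-\eps)\rho_s\int V&\le2\pi g\rho_s(N-N_s)+Cg^2\sigma_s+C\theta g\rho N,\\
\int V^2&\le Cg^2\sigma_s+Cg^2\rho N .
\end{align*}
By Proposition~\ref{P2}, $\langle\sigma_s\rangle\le\cN+NR^{-2}\lesssim\cT+\rho N/\theta$. Therefore
\begin{align*}
(1-\eps)\cT_s-\cW_s\ge{}&(1-\eps)2\pi\rho_sN_s-2\pi g\rho_s(N-N_s)\\
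&-C\big(\theta g+g^2\theta^{-2}\big)\rho N-Cg^2\theta^{-1}\cT .
\end{align*}
Multiply by $c_s$, sum over $s$ and use Proposition~\ref{P1}. The part of the energy not yet used is $\eps\sum_sc_s\cT_s\ge\eps c_-\cT$. It absorbs the terms containing $\cT$ if we take $\eps=C'g^2/\theta$ with $C'$ large enough. This $\eps$ is at most $\frac12$ for large $L$. The numbers $\eps$, $\theta g$ and $g^2\theta^{-2}$ are all $O(L^{-4/3})$, and
\[
\sum_sc_s\rho_s(N-N_s)=|\Lambda|\sum_{s<t}(c_s+c_t)\rho_s\rho_t .
\]
Since $2\pi g\le4\pi/L$, the lower bound follows. \qed
\end{proof}

\begin{proof}[of the upper bound in \eqref{eos}]
Divide $\Lambda$ into $K^2$ equal open squares, where $K:=\lfloor\sqrt N/L^2\rfloor\ge1$. Their side $\ell$ satisfies $L^4\le\rho\ell^2\le4L^4$. Distribute each species among them as evenly as possible, so that every small square receives $n_s=\rho_s\ell^2+O(1)$ particles of species $s$.

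Apply Proposition~\ref{P3} in each small square with $r=\ell L^{-8A-2}$. Then $\tau\lesssim L^{-1}$ and $\ln(a_{st}/r)=\frac12L+O(\ln L)$. So its hypotheses hold for large $L$, and $g_{st}=2/L+O(L^{-2}\ln L)$. The energy of each small square, divided by $\ell^2$, is therefore at most
\[
\sum_s2\pi c_s\rho_s^2-\frac{4\pi}L\sum_{s<t}(c_s+c_t)\rho_s\rho_t+C\rho^2\Big((\rho\ell^2)^{-1/2}+\frac{\ln L}{L^2}\Big).
\]
The error is $O(\rho^2L^{-2}\ln L)$. Adding the energies of the small squares by Lemma~\ref{L6} finishes the proof of Theorem~\ref{T2}. \qed
\end{proof}

\end{document}
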